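\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\PP{{\mathbb P}}
\newcommand\XX{{\mathcal X}}
\newcommand\YY{{\mathcal Y}}
\newcommand\SL{{\mathrm{SL}}}
\newcommand\tilJ{{\widetilde J}}

\title{Rational points on $X_0^+(p^r)$ and the function $\Delta(\tau)/\Delta(p\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Bilu, Parent and Rebolledo: if $p\ge 11$ is a prime other than $13$ and $r>1$, every rational point of $X_0^+(p^r)$ is a cusp or a CM point. The only deep input is Mazur's theorem on the Eisenstein quotient. Runge's method, the isogeny estimates, the Gross formula and the computer search of the original proof are replaced by the study of one modular unit on one $p$-adic disc. The argument is the same for all $p$.
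\medskip

AMS 2020 Mathematics Subject Classification 11G18 (primary), 11G05, 11G16 (secondary).
\end{abstract}

\section{Introduction}

Let $p$ be a prime and $r>1$ an integer. The Atkin--Lehner involution $w_{p^r}$ of the modular curve $X_0(p^r)$ sends a cyclic isogeny of degree $p^r$ to its dual, and the quotient curve is denoted by $X_0^+(p^r)$. A rational point of this quotient is called \textsl{trivial} if it is a cusp or a CM point. The case $r=2$ is of special interest, because $X_0^+(p^2)$ is isomorphic to the curve $X_{\mathrm{split}}(p)$ which occurs in Serre's uniformity problem~\cite{Se72}.

The study of these rational points was begun by Mazur \cite{Ma77,Ma78} and Momose \cite{Mo84,Mo86}. Parent~\cite{Pa05} and Rebolledo~\cite{Re08} proved their triviality for sets of primes of positive density, and Bilu and Parent \cite{BP11,BP11b} for all large primes. Bilu, Parent and Rebolledo \cite[Theorem~1.1]{BPR13} then obtained the following result.

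\begin{theorem}
\label{MT}
Let $p\ge 11$ be a prime, $p\ne 13$, and let $r>1$. Then every point of $X_0^+(p^r)(\Q)$ is a cusp or a CM point.
\end{theorem}

In particular, for these primes the mod~$p$ Galois image of a non-CM elliptic curve over~$\Q$ never lies in the normalizer of a split Cartan subgroup, and no quadratic $\Q$-curve has degree~$p^r$.

The proof in~\cite{BPR13} starts from the integrality of the $j$-invariant, which comes from Mazur's method. Runge's method bounds the height of an integral point from above, and the isogeny theorem of Gaudron and R\'emond~\cite{GR14}, a result of transcendence theory, bounds it from below. This settles $p>1.7\cdot 10^{11}$. The remaining primes are treated by a second method, based on the winding quotient and the Gross formula, together with a computer sieve. We know of no other proof, and recent accounts \cite{HKL25,Tu26} refer to this one. (The conditional and announced results on Serre's problem discussed in~\cite{Tu26} concern only large primes.)

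The purpose of this article is to show that, once integrality is known, a short direct argument suffices. A non-trivial rational point gives a chain of $r$ isogenies of degree~$p$, that is, distinct points $x_1,\dots,x_r$ of $X_0(p)$ over a field $K$ of degree at most~$2$. These points lie in one $p$-adic residue disc. We evaluate on them the function
$$
f(\tau)=\Delta(\tau)/\Delta(p\tau)
$$
and make three observations.
\begin{itemize}
\item
The ratios $f(x_i)/f(x_{i+1})$ are units of $K$, of absolute value less than~$1$ at every real place. So $K$ is imaginary, and it follows that $f(x_1)=\dots=f(x_r)$.
\item
The differential equation of $\Delta$ shows that $f$ takes no value more than twice on the disc. This already excludes $r\ge 3$.
\item
For $r=2$, a congruence modulo $p^3$ between two quadratic integers of norm $p$ forces $f$ to take the same value at a third point, the canonical lift.
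\end{itemize}

Several ingredients are borrowed. The results of Section~\ref{sint} are due to Mazur, Momose, Parent and Merel \cite{Ma78,Mo84,Mo86,Pa05,Me07}; we include proofs, modelled on the appendix of~\cite{BP11}. The unit used for Runge's method in~\cite{BP11} is, up to a constant, a power of $f(\tau)/f(p\tau)$. The work closest to ours is that of Parent~\cite{Pa05} and Merel~\cite{Me07}, recalled in \cite[Section~4]{BPR13}. They too compare $x_1$ and $x_r$ in a residue disc at~$p$, and $df/f$ is among the differentials of the generalized Jacobian used by Merel. Their criterion requires a differential which does not vanish at the given point modulo~$p$, and the sieve of~\cite{BPR13} serves to find one. We use only $df/f$ and allow it to vanish. What makes this possible is the combination of the three observations above, which appears to be new. The use of a differential equation to exclude a multiple zero goes back to Igusa~\cite{Ig58}. The description of the Serre--Tate canonical lift as a fixed point (see~\cite{Dw69}) and the arithmetic of quotients of $\Delta$ (see \cite[Chapter~12]{La87}) are classical.

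\paragraph{Plan of the article}
Section~\ref{sint} describes the reductions of the points $x_i$. In Section~\ref{sunit} we show that $f$ takes the same value at all of them, and in Section~\ref{sdisc} we study $f$ on a residue disc. Theorem~\ref{MT} is proved in Section~\ref{sproof}.

\paragraph{Convention}
Throughout, $p\ge 11$ is a prime, $|\cdot|_p$ is the $p$-adic absolute value with $|p|_p=1/p$, and $w$ is the Atkin--Lehner involution of $X_0(p)$. We write $q=e^{2\pi i\tau}$ and $\Delta=\eta^{24}=q\prod_{n\ge1}(1-q^n)^{24}$. The point $\tau$ of $Y_0(N)(\C)$ is the isogeny $\C/(\Z+\tau\Z)\to\C/(\Z+N\tau\Z)$ induced by multiplication by~$N$.

\section{Reduction of rational points}
\label{sint}

Let $\XX$ be the normalization of the $j$-line $\PP^1_\Z$ in $X_0(p)$, and $\YY\subset\XX$ the open subscheme where $j$ is finite. We use the following standard facts; see \cite[VI.6 and VII.2]{DR73} or \cite[II.1]{Ma77}.
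\begin{itemize}
\item
The involution $w$ extends to $\XX$. The complement of $\YY$ consists of two disjoint sections $\infty$ and $0=w\infty$, and $q$ is a formal parameter along~$\infty$.
\item
The scheme $\XX$ is smooth over $\Z$ outside the supersingular points in characteristic~$p$. Its fibers are irreducible, except the fiber at~$p$. This fiber has two components $Z_\infty$ and $Z_0=wZ_\infty$, which meet exactly at the supersingular points. The component $Z_\infty$ contains the cusp $\infty$, is mapped isomorphically onto $\PP^1_{\F_p}$ by~$j$, and on it we have $j\circ w=j^p$.
\item
If an elliptic curve $E$ over a $p$-adic field has ordinary or multiplicative reduction, the $p$-torsion of its formal group has order~$p$ and is called the \textsl{canonical subgroup}. The point $(E,C)$ then reduces into $Z_\infty$ if and only if $C$ is canonical.
\end{itemize}

We now fix notation for the whole article. Suppose that $P\in X_0^+(p^r)(\Q)$ is non-trivial, with $r>1$. Let $x$ be a point of $Y_0(p^r)$ above~$P$, and $K=\Q(x)$. Either $K=\Q$, or $K$ is quadratic and its non-trivial automorphism $\sigma$ sends $x$ to $w_{p^r}x$. By \cite[VI.3.2]{DR73}, the point $x$ comes from a cyclic isogeny defined over~$K$. We factor it into isogenies of degree~$p$,
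$$
E_0\longrightarrow E_1\longrightarrow\cdots\longrightarrow E_r,
$$
and denote by $x_i\in Y_0(p)(K)$ the point defined by $E_{i-1}\to E_i$. Thus $j(wx_i)=j(x_{i+1})$. As there is no complex multiplication, the invariants $j(E_i)$ are pairwise distinct, and therefore
\begin{equation}
\label{edist}
\text{$x_1,\dots,x_r$ are pairwise distinct non-CM points.}
\end{equation}
Replacing $x$ by $w_{p^r}x$ replaces $x_i$ by $wx_{r+1-i}$; we call this \textsl{reversing the chain}. In particular,
\begin{equation}
\label{esig}
x_i^\sigma=wx_{r+1-i}\qquad\text{if $K$ is quadratic.}
\end{equation}

In this section we prove the following known statement.

\begin{theorem}[Mazur, Momose, Parent, Merel]
\label{tred}
\leavevmode
\begin{enumerate}
\item
For every place $v\mid p$ of $K$ we have $K_v=\Q_p$, and $x_1,\dots,x_r$ have the same reduction at~$v$. This reduction is not supersingular.
\item
If $p\ne13$, the invariants $j(E_i)$ are algebraic integers.
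\end{enumerate}
\end{theorem}

\subsection{The fiber at $p$: proof of Theorem~\ref{tred}(i)}

\begin{lemma}
\label{lcan}
Let $E$ be an elliptic curve over a field $F$ with $[F:\Q_p]\le2$, having two distinct Galois-stable subgroups $C$ and $C'$ of order~$p$. Then $E$ is not potentially supersingular, and one of $C$, $C'$ is canonical (over an extension where $E$ is semistable).
\end{lemma}

\begin{proof}
We may replace $E$ by a quadratic twist. If $j(E)$ is not integral, we may thus assume that $E$ is a Tate curve. Otherwise the minimal discriminant has valuation $0,2,3,4,6,8,9$ or~$10$. A ramified twist changes this by $6$ modulo~$12$, so we may assume it is $0,3,4,8$ or~$9$, and then $E$ acquires good reduction over an extension of degree at most~$4$. In all cases $E$ is semistable over a field $F'$ of absolute ramification index $e\le 8<p-1$. Let $v$ be the valuation with $v(F'^\times)=\Z$.

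Suppose that the reduction is supersingular, and let $T$ be a parameter of the formal group. By Weierstrass preparation applied to $[p](T)/T$, the positive numbers $v(T(Q))$, for $0\ne Q\in E[p]$, have sum~$e$. Their minimum $\mu$ therefore satisfies $(p^2-1)\mu\le e$. The points with $v(T(Q))>\mu$ form a proper subgroup of $E[p]$, which meets one of $C,C'$, say~$C$, trivially. The product of the $T(Q)$ for $0\ne Q\in C$ lies in $F'$ and has valuation $(p-1)\mu$. Hence $(p-1)\mu\ge1$ and $e\ge p+1$, a contradiction.

So there is a canonical subgroup $W$, and the inertia group of $F'$ acts trivially on $E[p]/W$. If neither $C$ nor $C'$ were equal to~$W$, both would be isomorphic to $E[p]/W$, and inertia would act trivially on $E[p]$. By the Weil pairing it would fix the $p$-th roots of unity, which is impossible since $e<p-1$.
\end{proof}

Let $v\mid p$ and $0<i<r$. The points $wx_i$ and $x_{i+1}$ are given by two subgroups of $E_i$, which are distinct because our isogeny is cyclic. By the lemma, their reductions are not supersingular, and exactly one of them lies on~$Z_\infty$. Hence $x_1,\dots,x_r$ all reduce into the same component, and $wx_1,\dots,wx_r$ into the other.

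If $K$ is quadratic, \eqref{esig} shows that $x_1$ and $x_1^\sigma$ reduce into different components. Since both components are defined over~$\F_p$, the automorphism $\sigma$ cannot fix~$v$. Thus $K_v=\Q_p$ in all cases. Reversing the chain if necessary, we may assume that the $x_i$ reduce into~$Z_\infty$. In $\PP^1(\F_p)$ we then have
$$
j(x_{i+1})=j(wx_i)\equiv j(x_i)^p\equiv j(x_i),
$$
so the reductions coincide. \qed

\subsection{Integrality: proof of Theorem~\ref{tred}(ii)}

Let $J=J_0(p)$ and let $\T\subset\mathrm{End}(J)$ be the Hecke algebra, an order in a product of number fields. Let $S$ be the group of cusp forms $g=\sum a_m(g)q^m$ of weight $2$ on $\Gamma_0(p)$ with coefficients in~$\Z$. Pull-back to $X_0(p)$ identifies the invariant differentials on the N\'eron model of $J$ over $\Z$ with the forms $g\,dq/q$ for $g\in S$, and the pairing $(t,g)\mapsto a_1(tg)$ between $\T$ and $S$ is perfect (see \cite[II.6 and II.9]{Ma77} and \cite[Section~2]{Ma78}). Our one deep input is the following \cite[Theorems~1 and~4, and II.17.10]{Ma77}.

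\begin{theorem}[Mazur]
\label{tmaz}
Let $p\ne 13$. There is an ideal $\mathfrak a$ of $\T$ such that the quotient $\tilJ=J/\mathfrak aJ$, called the Eisenstein quotient, has the following properties. The involution $w$ acts on $\tilJ$ as $-1$. The group $\tilJ(\Q)$ is generated by the image of $(0)-(\infty)$, and has order $n=(p-1)/\gcd(p-1,12)$.
\end{theorem}

Note that $n>2$, because $p-1$ does not divide~$24$. We also recall a standard property of formal groups over~$\Z_\ell$. If a rational torsion point of an abelian variety over $\Q$ reduces to zero in the N\'eron model at a prime~$\ell$, then it is zero if $\ell$ is odd, and is killed by $2$ if $\ell=2$.

Let $\phi:X_0(p)\to\tilJ$ send $y$ to the class of $(y)-(\infty)$. It extends to a morphism from the smooth part of $\XX$ to the N\'eron model. The point $\phi(x_1)-\phi(x_r)$ is rational, by~\eqref{esig} and because $w=-1$ on~$\tilJ$. So it is a torsion point. By part~(i) it reduces to zero at~$p$, whence
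\begin{equation}
\label{ephi}
\phi(x_1)=\phi(x_r).
\end{equation}

Suppose that one of the $j(E_i)$, and hence each of them, is non-integral at a place $v$ above a prime~$\ell$. Then $x_1$ and $x_r$ reduce to cusps at~$v$. If these cusps were different, \eqref{ephi} would show that $\phi(0)$ reduces to zero at~$\ell$, contrary to $n>2$. After reversing the chain if necessary, both points therefore reduce to~$\infty$.

Since $\tilJ\ne0$, there is a non-zero $t\in\T$ with $t\mathfrak a=0$. Dividing by a power of~$\ell$, we may assume that $t\notin\ell\T$. The map $\psi:X_0(p)\to J$ sending $y$ to $t\bigl((y)-(\infty)\bigr)$ factors through~$\phi$, so $\psi(x_1)=\psi(x_r)$. Choose $g\in S$ with $\ell\nmid a_1(tg)$. The corresponding differential pulls back under $\psi$ to $(a_1(tg)+\cdots)\,dq$. Hence some formal coordinate of $\psi$ along $\infty$ is a series $b_1q+b_2q^2+\cdots\in\Z_\ell[[q]]$ with $b_1$ a unit. Such a series is injective on the open unit disc of~$K_v$. Thus $x_1=x_r$, contradicting~\eqref{edist}. \qed

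\section{Values of a modular unit}
\label{sunit}

The function $f(\tau)=\Delta(\tau)/\Delta(p\tau)$ belongs to $\Q(X_0(p))$, and the formula $\Delta(-1/\tau)=\tau^{12}\Delta(\tau)$ gives
\begin{equation}
\label{efw}
f\circ w=p^{12}/f.
\end{equation}
The goal of this section is the following result.

\begin{theorem}
\label{tequal}
Assume that the $j(E_i)$ are algebraic integers. Then $K$ is an imaginary quadratic field and $f(x_1)=\dots=f(x_r)$.
\end{theorem}

\subsection{Finite and real places}

\begin{proposition}
\label{pfin}
The function $f$ is regular on $\YY$ and invertible on $\YY\smallsetminus Z_0$.
\end{proposition}

\begin{proof}
As $\YY$ is normal, it suffices to find the divisor of $f$. There is no zero or pole on the generic fiber. The $q$-expansion of $f$ is a unit of $\Z((q))$, so there is none along a vertical component meeting the section~$\infty$. This leaves only~$Z_0$, along which $f$ vanishes by~\eqref{efw}.
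\end{proof}

\begin{proposition}
\label{preal}
For every embedding $K\hookrightarrow\R$ and every $0<i<r$ we have $|f(x_i)|<|f(x_{i+1})|$.
\end{proposition}

\begin{proof}
Write $s=\mathrm{Im}\,\tau$. The function $\lambda(\tau)=\log\bigl(s^6|\Delta(\tau)|\bigr)$ is invariant under $\SL_2(\Z)$, so we may regard it as a function of a complex elliptic curve. Since $\log|f(x_i)|=\lambda(E_{i-1})-\lambda(E_i)+6\log p$, we have to prove that
\begin{equation}
\label{econc}
\lambda(E_{i-1})+\lambda(E_{i+1})-2\lambda(E_i)<0.
\end{equation}
For $s\ge1/2$ we have $|q|\le e^{-\pi}$, and the product for $\Delta$ gives
\begin{equation}
\label{elam}
\bigl|\lambda(\tau)-6\log s+2\pi s\bigr|\le\frac{24|q|}{(1-|q|)^2}<1.2 .
\end{equation}
As $\log s\le s-1$, it follows that $\lambda<0$ on the standard fundamental domain, hence everywhere.

The chain is defined over~$\R$. So $E_i=\C/\Lambda$ for a lattice $\Lambda$ stable under complex conjugation, and $E_{i\pm1}$ are given by two distinct stable lattices containing $\Lambda$ with index~$p$. There are only two such lattices, because conjugation has eigenvalues $1$ and $-1$ on $p^{-1}\Lambda/\Lambda$. Among the non-zero elements of $\Lambda$ which are real or purely imaginary, choose a shortest one, and divide all three lattices by it. They remain stable. Now $\Lambda=\Z+\tau\Z$, and $s\ge1/2$ because $\tau-\bar\tau\in\Lambda$.

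The lattice $p^{-1}\Z+\Lambda$ is stable and homothetic to $\Z+p\tau\Z$. Thus one of the numbers $\lambda(E_{i\pm1})$ equals $\lambda(p\tau)$, and the other is negative. By~\eqref{elam}, the left-hand side of~\eqref{econc} is less than
$$
\lambda(p\tau)-2\lambda(\tau)<6\log(p/s)-2\pi(p-2)s+3.6\le 6\log(2p)-\pi(p-2)+3.6 .
$$
The last expression decreases with~$p$, and is less than $-6$ for $p=11$.
\end{proof}

\subsection{Proof of Theorem~\ref{tequal}}

The $x_i$ are integral points of~$\YY$. Put $u=f(x_i)/f(x_{i+1})$. By Proposition~\ref{pfin}, $u$ is a unit at every finite place not dividing~$p$. Let $v\mid p$. By Theorem~\ref{tred}(i), the points $x_i$ and $x_{i+1}$ have the same non-supersingular reduction. If it lies on~$Z_\infty$, then $f$ is invertible there, and $u\in1+p\Z_p$. If it lies on~$Z_0$, the same conclusion follows from $u=f(wx_{i+1})/f(wx_i)$.

So $u$ is a unit of~$K$, and has norm $\pm1$. By Proposition~\ref{preal}, the field $K$ can be neither $\Q$ nor a real quadratic field. Hence it is imaginary quadratic, and $u$ is a root of unity. The group $1+p\Z_p$ is torsion-free, so $u=1$. \qed

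\section{Ordinary residue discs}
\label{sdisc}

This section is purely local. Fix a non-cuspidal $\F_p$-point of $Z_\infty\smallsetminus Z_0$, and let $D$ be the set of points of $Y_0(p)(\Q_p)$ reducing to it. If $j_0\in\Z_p$ is any lift of its $j$-invariant, the completed local ring of $\XX$ at this point is $\Z_p[[j-j_0]]$, and $j$ identifies $D$ with $j_0+p\Z_p$. This includes the cases $j_0\equiv0$ and $j_0\equiv1728$, since $j$ is a coordinate on all of $Z_\infty$.

By a \textsl{unit root} we mean an element of $\Z_p^\times$ which is a root of a polynomial $X^2-aX+p$ with $a\in\Z$ and $a^2<4p$.

\begin{theorem}
\label{tdisc}
\leavevmode
\begin{enumerate}
\item
There is a CM point $x_*\in D$ such that $f(x_*)$ is the twelfth power of a unit root, and
$$
|j(wy)-j(x_*)|_p\le p^{-1}|j(y)-j(x_*)|_p\qquad\text{for all $y\in D$.}
$$
\item
If $y_1,y_2\in D$ are distinct and $f(y_1)=f(y_2)$, then
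$$
|f(y)-f(y_1)|_p=|j(y)-j(y_1)|_p\,|j(y)-j(y_2)|_p\qquad\text{for all $y\in D$.}
$$
\end{enumerate}
\end{theorem}

\subsection{The canonical lift: proof of Theorem~\ref{tdisc}(i)}

The function $j\circ w$ is regular on $\YY$ and equals $j^p$ on~$Z_\infty$. On $D$ we thus have $j\circ w=\varphi(j)$, where $\varphi(j)\in j^p+p\Z_p[[j-j_0]]$. The map $\varphi$ sends $j_0+p\Z_p$ to itself, and satisfies $|\varphi(z)-\varphi(z')|_p\le p^{-1}|z-z'|_p$ on this set. So it has a fixed point. The corresponding point $x_*\in D$ satisfies the required inequality.

Being a zero of the non-constant function $j-j\circ w$, the point $x_*$ is algebraic. Identify the algebraic closures of $\Q$ in $\bar\Q_p$ and in~$\C$, and let $\tau$ represent~$x_*$. Since $j(\tau)=j(p\tau)$, we have $\Z+p\tau\Z=\alpha(\Z+\tau\Z)$ for some $\alpha\in\C$. Then $\alpha$ is an endomorphism of degree~$p$. So $x_*$ is a CM point, and $\alpha$ is an imaginary quadratic integer of norm~$p$. As a function of lattices, $\Delta$ is homogeneous of degree $-12$, which gives $f(x_*)=\alpha^{12}$. By Proposition~\ref{pfin}, $\alpha$ is a $p$-adic unit. Its conjugate $p/\alpha$ is not, so $\alpha\in\Q_p$, and $\alpha$ is a unit root. \qed

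\subsection{A differential equation: proof of Theorem~\ref{tdisc}(ii)}

Let $\bar f\in\F_p(j)$ be the restriction of $f$ to~$Z_\infty$, and let a prime denote $d/dj$.

\begin{lemma}
\label{lode}
The function $\bar f'/\bar f$ has no multiple zero on the affine $j$-line.
\end{lemma}

\begin{proof}
Let $\theta=q\,d/dq$, and let $G_2,G_4,G_6$ be the Eisenstein series of level one with constant term~$1$. We have $j=G_4^3/\Delta$ and $j-1728=G_6^2/\Delta$, and Ramanujan's identities
$$
\theta\Delta=G_2\Delta,\qquad 12\,\theta G_2=G_2^2-G_4,\qquad 3\,\theta G_4=G_2G_4-G_6,\qquad 2\,\theta G_6=G_2G_6-G_4^2 .
$$
They give
$$
\theta j=-\frac{G_4^2G_6}{\Delta},\qquad \frac{\theta^2j}{\theta j}=\frac{G_2}6-\frac{2G_6}{3G_4}-\frac{G_4^2}{2G_6}.
$$
Put $L=\Delta'/\Delta=G_2/\theta j$. Then
$$
12L'=\frac{-G_2^2-G_4+8G_2G_6/G_4+6G_2G_4^2/G_6}{(\theta j)^2}
=-L^2-\frac1{j(j-1728)}-\frac{8L}j-\frac{6L}{j-1728},
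$$
that is,
\begin{equation}
\label{eode}
j(j-1728)(12L'+L^2)+(14j-13824)L=-1 .
\end{equation}
This is an identity in $\Z((q))=\Z((1/j))$, so it can be reduced modulo~$p$. The $q$-expansion of $\bar f$ is $\Delta^{1-p}$, and hence $L$ reduces to $\bar f'/\bar f$. At a multiple zero of this function the left-hand side of~\eqref{eode} would vanish, which is absurd.
\end{proof}

Now expand $f$ in $\Z_p[[j-j_0]]$. Since $f-f(y_1)$ vanishes at the two points $y_1$ and~$y_2$, we can write
$$
f-f(y_1)=\bigl(j-j(y_1)\bigr)\bigl(j-j(y_2)\bigr)\,U,\qquad U\in\Z_p[[j-j_0]].
$$
Suppose that the constant term of $U$ is divisible by~$p$. Then $\bar f-\bar f(j_0)$ vanishes to order at least $3$ at $j_0 \bmod p$. As $\bar f(j_0)\ne0$ by Proposition~\ref{pfin}, the function $\bar f'/\bar f$ has a multiple zero there, contrary to the lemma. So $|U(y)|_p=1$ for all $y\in D$. \qed

\section{Triviality of the rational points}
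\label{sproof}

The preceding results are enough for $r\ge3$. For $r=2$ we need two more lemmas.

\subsection{Unit roots}

\begin{lemma}
\label{leta}
Assume that $r=2$ and that the $j(E_i)$ are algebraic integers. Then $f(x_1)=\beta^{12}$ for an integer $\beta$ of $K$ of norm~$p$.
\end{lemma}

\begin{proof}
Recall that $\prod_{d\mid N}\eta(d\tau)^{m_d}$ belongs to $\Q(X_0(N))$ provided that $\sum m_d=0$, that $24$ divides both $\sum dm_d$ and $\sum(N/d)m_d$, and that $\prod d^{m_d}$ is a rational square \cite[Proposition~3.2.1]{Li75}. Since $24$ divides $p^2-1$ and $6(p-1)^2$, the functions
$$
h=\frac{\eta(\tau)}{\eta(p^2\tau)},\qquad k=\left(\frac{\eta(\tau)\eta(p^2\tau)}{\eta(p\tau)^2}\right)^6
$$
belong to $\Q(X_0(p^2))$. The involution $w_{p^2}$ is induced by $\tau\mapsto-1/(p^2\tau)$, and $\eta(-1/\tau)=\sqrt{-i\tau}\,\eta(\tau)$. Hence $h\circ w_{p^2}=p/h$ and $k\circ w_{p^2}=k$. By Theorem~\ref{tequal} the field $K$ is quadratic, so $x^\sigma=w_{p^2}x$. It follows that $\beta=h(x)$ has norm~$p$ and that $k(x)\in\Q$.

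If $\tau$ represents~$x$, then $\tau$ and $p\tau$ represent $x_1$ and~$x_2$. Therefore
$$
k(x)^4=f(x_1)/f(x_2),\qquad f(x_1)=k(x)^2\beta^{12}.
$$
Theorem~\ref{tequal} gives $k(x)^4=1$, so the rational number $k(x)$ is $\pm1$, and $f(x_1)=\beta^{12}$. Finally, $\beta$ is integral by Proposition~\ref{pfin}.
\end{proof}

The next lemma plays a congruence against an archimedean bound, as is done for isogeny characters in~\cite{Ma78}.

\begin{lemma}
\label{lweil}
If $\alpha$ and $\beta$ are unit roots and $\alpha^{12}\equiv\beta^{12}\pmod{p^3}$, then $\alpha^{12}=\beta^{12}$.
\end{lemma}

\begin{proof}
Put $\rho=\beta/\alpha$. By Hensel's lemma, $\rho\equiv\zeta\pmod{p^3}$ for some $\zeta\in\Z_p$ with $\zeta^{12}=1$. The number $c=\zeta+\zeta^{-1}$ either belongs to $\{0,\pm1,\pm2\}$ or satisfies $c^2=3$. With the integers $a=\alpha+p/\alpha$ and $b=\beta+p/\beta$, form the polynomial
\begin{equation}
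\label{eR}
R(X)=pX^2-abX+a^2+b^2-4p=\bigl(X-\rho-\rho^{-1}\bigr)\Bigl(pX-\alpha\beta-\frac{p^2}{\alpha\beta}\Bigr).
\end{equation}
The factorization shows that $R(c)\equiv0\pmod{p^3}$. Over the reals, write $a=2\sqrt p\cos A$ and $b=2\sqrt p\cos B$. Then the roots $\xi_\pm=2\cos(A\pm B)$ of $R$ lie in $[-2,2]$.

If $c\in\Z$, then $R(c)$ is an integer of absolute value at most $16p<p^3$. If $c^2=3$, then $R(c)R(-c)$ is the integer $p^2(3-\xi_+^2)(3-\xi_-^2)$, of absolute value at most $9p^2<p^3$. In either case this integer is divisible by~$p^3$, so it is zero, and $c$ or $-c$ is a root of~$R$. The last factor in~\eqref{eR} takes only unit values on~$\Z_p$. Hence $\rho+\rho^{-1}=\pm c$, which means that $\rho=\pm\zeta^{\pm1}$. So $\rho^{12}=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{MT}}

Let $p\ne13$, and suppose that a non-trivial point $P$ exists. By Theorem~\ref{tred}, the $j(E_i)$ are integral and we may embed $K$ in~$\Q_p$. After reversing the chain if necessary, $x_1,\dots,x_r$ lie in one disc $D$ as in Section~\ref{sdisc}. They are distinct by~\eqref{edist}, and $f(x_1)=\dots=f(x_r)$ by Theorem~\ref{tequal}. Theorem~\ref{tdisc}(ii) now gives
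\begin{equation}
\label{efinal}
|f(y)-f(x_1)|_p=|j(y)-j(x_1)|_p\,|j(y)-j(x_2)|_p\qquad\text{for all $y\in D$.}
\end{equation}

If $r\ge3$, take $y=x_3$. The left-hand side of~\eqref{efinal} is zero and the right-hand side is not, a contradiction.

If $r=2$, take $y=x_*$. This is a CM point, so it differs from $x_1$ and~$x_2$. Since $j(x_2)=j(wx_1)$, Theorem~\ref{tdisc}(i) yields
$$
0<|j(x_*)-j(x_1)|_p\le p^{-1},\qquad 0<|j(x_*)-j(x_2)|_p\le p^{-2}.
$$
We have $f(x_*)=\alpha^{12}$ with $\alpha$ a unit root, and $f(x_1)=\beta^{12}$ with $\beta$ as in Lemma~\ref{leta}. The field $K$ is imaginary and $f(x_1)\in\Z_p^\times$, so $\beta$ is a unit root as well. Thus \eqref{efinal} reads
$$
0<|\alpha^{12}-\beta^{12}|_p\le p^{-3},
$$
which contradicts Lemma~\ref{lweil}. \qed

\begin{remark}
The hypothesis $p\ne13$ was needed only for Theorem~\ref{tred}(ii), whose proof fails in level $13$ because $J_0(13)=0$. Our argument therefore also shows that every rational point of $X_0^+(13^r)$, $r>1$, with integral $j$-invariants is a CM point. The full set $X_0^+(13^2)(\Q)$ was determined in~\cite{BDMTV19} by the quadratic Chabauty method.
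\end{remark}

\end{document}
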